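# The Cameron–Erdős problem in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Schur triple* is a triple $(x,y,x+y)$, and a set is *sum-free* if it contains none. Let $\mathrm{sf}_d(n)$ be the number of sum-free subsets of $[n]^d$, and let $M=M_d(n)$ be their maximum size. Clearly $\mathrm{sf}_d(n)\ge 2^M$. The Cameron–Erdős problem asks whether this is tight up to a constant factor. The source paper of Liu, Wang, Wilkes and Yang does not consider this counting problem.

**Previous results.** These are quoted from memory, as I could not search the literature.

* Green and Sapozhenko independently proved the Cameron–Erdős conjecture, $\mathrm{sf}_1(n)=O(2^M)$.
* Elsholtz and Rackham proved $M_2(n)=\frac35n^2+O(n)$. The limiting density $M_d(n)/n^d$ was found by Lepsveridze and Sun for small $d$, and by Keevash and Lim for all $d$.
* Ghosal (2025) proved $\mathrm{sf}_2(n)=2^{M+O(n)}$, as conjectured by Elsholtz and Rackham.
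* For $d\ge3$, the best bound I know is $\mathrm{sf}_d(n)=2^{M+o(n^d)}$, from hypergraph containers and the removal lemma.

We obtain an asymptotic formula for $\mathrm{sf}_d(n)$ itself, for every $d\ge2$. Write $\sigma(x)$ for the coordinate sum of $x$, and put
$$S_u=[n]^d\setminus\Big(\{x\in[n-1]^d:\sigma(x)<u\}\cup\{z\in\{2,\dots,n\}^d:\sigma(z)\ge2u\}\Big).$$
This set is sum-free, since summands lie in $[n-1]^d$ and sums lie in $\{2,\dots,n\}^d$.

**Theorem 1.** *Fix $d\ge2$.*

*(a) For some $c>0$,*
$$\mathrm{sf}_d(n)=\big(1+O(2^{-c\sqrt n})\big)\sum_{u=1}^{dn}2^{|S_u|}=\Theta(2^{M}).$$
*Almost every sum-free subset of $[n]^d$ is contained in some $S_u$.*

*(b) For large $n$, every maximum sum-free subset of $[n]^d$ equals some $S_u$.*

**Corollary 2.** *For large $n$ we have $M_2(n)=\lfloor 3n(n+1)/5\rfloor$, and*
$$\mathrm{sf}_2(n)\sim 2^{3n(n+1)/5}\sum_{j\in\mathbb Z,\ j\equiv n+1\ (\mathrm{mod}\ 5)}2^{-j(j-1)/10}.$$

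Indeed, only $u$ near $4n/5$ matter, and for these, with $j=5u-4n-4$,
$$|S_u|=n^2-\binom{u-1}2-\binom{2n-2u+2}2=\frac{3n(n+1)}5-\frac{j(j-1)}{10}.$$

**Method and credit.** The key idea of the source is stability through the pairing sets of Elsholtz and Rackham: a misplaced point pairs up other points, and one point of each pair must be missing. We use this to prove a stability theorem with no additive error, which is sharp enough for counting.

Weighting triples of one-dimensional fibres is an idea of Lepsveridze and Sun. I recall the existence of the coupling in Lemma 6 from Keevash and Lim, and I include a proof. The counting algorithm follows the container method of Kleitman–Winston, Sapozhenko, Balogh–Morris–Samotij and Saxton–Thomason.

Apart from textbook facts, we use two results, both only for $d=2$.

* **Removal lemma** (Green, 2005). A subset of a finite abelian group $\Gamma$ with $o(|\Gamma|^2)$ Schur triples can be made sum-free by deleting $o(|\Gamma|)$ elements.
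* **The source theorem.** A sum-free subset of $[n]^2$ of size $(\frac35-o(1))n^2$ lies in $\{\frac45n-o(n)\le\sigma\le\frac85n+o(n)\}$.

## 2. The stability theorem

Throughout, $n$ is large, $m=d-1$ and $N=n-2$. Constants may depend on $d$.

Let $f_l$ be the density of a sum of $l\ge2$ independent uniform variables on $[0,1]$. It is Lipschitz, log-concave and symmetric about $l/2$, with positive derivative on $(0,l/2)$. We parametrise the slice $\{x\in[0,1]^l:\sigma(x)=s\}$ by its first $l-1$ coordinates, so that its volume is $f_l(s)$. The number of points of $\{0,\dots,N\}^l$ with sum $s$ is $f_l(s/N)N^{l-1}+O(N^{l-2})$.

Put $f=f_d$. For $s\le d/3$ we have $f(s)\le f(2s)$. On $[d/3,d/2]$, $f(s)$ increases while $f(2s)$ decreases to $0$. So $\int_s^{2s}f$ has a unique maximiser $\rho\in(d/3,d/2)$, a simple zero of $2f(2s)-f(s)$. For $d=2$, $\rho=4/5$. Set $\rho_1=\rho_2=\rho$ and $\rho_3=d-2\rho<\rho$. Then
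$$f(\rho_1)=2f(\rho_3).\tag{1}$$

Let $V=\{0,\dots,N\}^m$ and $Q=V\times\{0,\dots,N\}$. Define
$$\iota_1(x)=\iota_2(x)=x+\mathbf 1,\qquad \iota_3(x)=n\mathbf 1-x.$$
The Schur triples of $[n]^d$ are exactly the triples $(\iota_1x^1,\iota_2x^2,\iota_3x^3)$ with $x^j\in Q$ and $x^1+x^2+x^3=N\mathbf 1$. We call $j$ the *type*. Type 2 is always a copy of type 1.

Given an integer $r$, put $r_1=r_2=r$, $r_3=dN+1-2r$, and $h_j(v)=r_j-\sigma(v)$ for $v\in V$.

A *tilt* $\lambda$ is a triple of affine functions $\lambda_j(v)=w\cdot v+b_j$ on $\mathbb R^m$ with $b_1=b_2$ and $N\sigma(w)+b_1+b_2+b_3=0$. Write $\|\lambda\|=\max_{j,\,v\in V}|\lambda_j(v)|$. Whenever $v^1+v^2+v^3=N\mathbf 1$,
$$\sum_j h_j(v^j)=N+1,\qquad\sum_j\lambda_j(v^j)=0.\tag{2}$$
Hence the set
$$I(r,\lambda)=[n]^d\setminus\bigcup_{j}\iota_j\{(v,x)\in Q:x<h_j(v)+\lambda_j(v)\}$$
is sum-free. Note that $I(r,0)=S_{r+d}$.

Fix a small $\eta>0$. Call $I(r,\lambda)$ a *template* if $|r-\rho N|\le\eta N$ and $\|\lambda\|\le\eta N$, and call it *straight* if $\lambda=0$. Each template is determined by two halfspaces, so there are $n^{O(1)}$ of them.

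For $C\subseteq[n]^d$, let $e(C)$ count the ordered Schur triples in $C$, and define
$$\Delta(C)=\min\Big\{\min_{I\text{ straight}}|C\setminus I|,\ \ n^m+\min_{I\text{ template}}|C\setminus I|\Big\},\qquad \kappa(C)=(M-|C|)^++\frac{e(C)}n.$$

**Theorem 3.** *There is $K=K(d)$ such that, for large $n$, every $C\subseteq[n]^d$ satisfies $\Delta(C)\le K\kappa(C)$.*

Theorem 1(b) is the case $\kappa=0$. Section 3 deduces Theorem 1(a), and Sections 4–6 prove Theorem 3.

## 3. From stability to counting

Two given points can be completed to a Schur triple by at most two points.

**Lemma 4.** *Let $I$ be a template. To each $p\in[n]^d\setminus I$, with $O(n^m)$ exceptions, we can assign $\Omega(n)$ pairs of distinct points of $I$ forming Schur triples with $p$, so that each point of $I$ is used $O(n)$ times altogether. If $I$ is straight, there are no exceptions.*

*Proof.* Put $\ell(x)=\sigma(x)-w\cdot(x_1,\dots,x_m)$ and $q_j=r_j+b_j$. The deleted points of type $j$ are those with $\ell(x)<q_j$. The coefficients $\ell_a$ of $\ell$ are $1+O(\eta)$. Also $q_j=(\rho_j+O(\eta))N$ and $\sum q_j=\ell(N\mathbf 1)+1$.

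Let $p=\iota_i(x)$ with $\ell(x)<q_i$, and let $j,j'$ be the other types. Put $z=N\mathbf 1-x$ and $\gamma=q_j/(q_j+q_{j'})$. Since $d-\rho>1$, two coordinates $z_a,z_b$ are $\Omega(N)$. For each integer $0\le s\le cN$, with $c$ small, obtain $y$ by rounding each coordinate of
$$\gamma z+s(\mathbf e_a/\ell_a-\mathbf e_b/\ell_b)$$
up or down. Then $0\le y\le z$. Assign the pair $\{\iota_j(y),\iota_{j'}(z-y)\}$ to $p$. This gives $\Omega(n)$ different pairs of distinct points.

We have $\ell(y)\ge q_j$ and $\ell(z-y)\ge q_{j'}$ unless $q_i-\ell(x)=O(1)$, which accounts for the exceptions. If $I$ is straight, then $\sigma(z)\ge q_j+q_{j'}$. Rounding so that $\sigma(y)=\lfloor\gamma\sigma(z)\rfloor$ then gives both inequalities with no exceptions.

The assigned points also survive the opposite deletion rule. Up to $O(\eta)$, we have $\sigma(y)/N\le d\rho_j/(d-\rho_i)$. This is less than $d-\rho_3$ if $j\le2$, and less than $d-\rho_1$ if $j=3$. The same applies to $z-y$.

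Finally, the types, $a$, $b$, $s$ and either point of the pair determine $z$ up to $O(1)$ choices. ∎

### Proof of Theorem 1(a)

We count sum-free sets $S$ according to $k=\Delta(S)$.

**Case $k\ge\sqrt n$.** Fix a template $I$ attaining $\Delta(S)$. Then $|S\setminus I|\le k$, and either $I$ is straight or $k\ge n^m$. Put $L=\lceil\log^2n\rceil$.

Start with $A=[n]^d$, $F=\emptyset$, $W=I$, and an empty multigraph $G$ on $A$. To *query* $v\in A$ means to remove it from $A$, and to add it to $F$ if $v\in S$. Removed vertices lose their edges. Repeatedly apply the first applicable rule below, breaking ties in a fixed order.

1. If $|I\setminus A|\ge kL$, or $G$ has at least $kL^3$ edges inside $I$, abort.
2. If some vertex has degree at least $L^2$, query it. If it is in $S$, also remove its neighbours from $A$.
3. If some $v\in A\setminus I$ forms Schur triples with $L^4$ disjoint pairs in $(A\cap W)\setminus\{v\}$, query it. If it is in $S$, add these $L^4$ pairs to $G$.
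4. If $W=I$, set $W=[n]^d$. Otherwise stop.

At all times $F\subseteq S\subseteq A\cup F$, no edge lies inside $S$, all degrees are at most $L^2$, and edge multiplicities are at most 2.

When $W$ changes, each nonexceptional $v\in A\setminus I$ has all but $O(L^4)$ of its pairs from Lemma 4 meeting $I\setminus A$. Double counting gives $|A\setminus I|=O(kL)$ from then on. Before that moment all edges lie in $I$. So only $O(kL)$ vertices that ever carry an edge are removed or lie outside $I$.

It follows that rule 2 gets $O(k/L)$ positive answers. It also follows that $O(kL^3)$ edges are ever created, so rule 3 gets $O(k/L)$ positive answers. Thus $|F|=O(k/L)$. The final set $F$ determines the run, so there are $2^{o(k)}$ runs.

In an aborted run, either $kL$ points of $I$ are decided or $G$ has a matching of size at least $kL/2$ inside $I$. There are $2^{O(k\log n)}$ choices for $S\setminus I$. So the run accounts for at most $2^{M-\Omega(kL)}$ sets.

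In a run that stops, each point of $A\setminus I$ lies in $O(L^4)$ Schur triples of $A$. Since $I$ is sum-free, $e(A)=O(kL^5)=o(kn)$. Also $\Delta(A)\ge k-|F|$. Theorem 3 gives $|A|\le M-k/(2K)$, and the run accounts for at most $2^{|A|}$ sets.

Summing over runs, templates and $k\ge\sqrt n$ gives $O(2^{M-c\sqrt n})$ sets.

**Case $1\le k<\sqrt n$.** Here $I$ is straight. There are $2^{O(\sqrt n\log n)}$ choices for $I$ and $S\setminus I$. By Lemma 4, a point of $S\setminus I$ forbids $\Omega(n)$ disjoint pairs in $I$. This case therefore contributes at most $2^{M-\Omega(n)}$.

**Case $k=0$.** These are the subsets of straight templates. Two distinct straight templates share at most $M-\Omega(n^m)$ points. Moreover,
$$|S_u|=n^d\int_{u/n}^{2u/n}f+O(n^m),$$
so every $S_u$ that is not a straight template has size at most $M-\Omega(n^d)$. This proves the asymptotic formula and the statement about almost all sets.

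Finally, for straight templates,
$$|S_{u+1}|-|S_u|=\big(2f(2u/n)-f(u/n)\big)n^m+O(n^{m-1}).$$
Since $\rho$ is a simple zero, $|S_u|$ drops by at least 1 with each step away from $\rho n$, apart from $O(1)$ steps. Hence $\sum_u2^{|S_u|}=O(2^M)$. ∎

## 4. Slices of the cube

### 4.1 An inequality for the boundary

For integers $1\le k\le\rho$ and types $i\ne j$, define
$$R_{ij}(k)=\max_{0\le z\le\rho_i-k}\frac{2^kf_{d-k}(\rho_i-k-z)}{f_{d-k}(\rho_j+z/2)},$$
with $R_{ij}(k)=0$ if $k>\rho_i$.

**Lemma 5.** *If $d\ge3$, then $\rho<3d/8$, and there is $\theta<1$ such that $R_{12}(k)+2R_{32}(k)\le\theta$ and $R_{13}(k)\le\theta$ for all such $k$.*

For $d=2$ there is no such $k$, and we set $\theta=0$.

*Proof.* For $l\ge3$, the function $p=p_{l,s}$ given by $p(x)=f_{l-1}(s-x)/f_l(s)$ is a log-concave density on $[0,1]$ with mean $s/l$. The standard recurrences for $f_l$ read
$$sp(0)+(l-s)p(1)=l-1,\qquad(\log f_l)'(s)=p(0)-p(1).\tag{3}$$
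By log-concavity, $p_{l,s}(0)$ is nonincreasing in $s$ and $p_{l,s}(1)$ is nondecreasing.

Let $q$ be the density on $[0,1]$ proportional to $e^{-\gamma x}$. It has mean $1/\gamma-1/(e^\gamma-1)$, and $q(1)=\gamma/(e^\gamma-1)$. If $p(1)>q(1)$, then $\{p>q\}$ is an interval containing 1, so $p$ has the larger mean. Taking $\gamma=5/3$ and $\gamma=2$ gives
$$s/l\le\tfrac{11}{30}\ \Rightarrow\ p(1)<0.39,\qquad s/l\le\tfrac13\ \Rightarrow\ p(1)<\tfrac13.\tag{4}$$

We now find $s\le3d/8$ with $f(s)>2f(2s)$ and $p_{d,s}(0)>4p_{d,s}(1)$. For $d\le5$, take $s=3d/8$:

| $d$ | $f(s)/f(2s)$ | $p_{d,s}(0)/p_{d,s}(1)$ |
|---|---|---|
| 3 | $13/6$ | $7$ |
| 4 | $23/8$ | $6$ |
| 5 | $1931/496$ | $2003/343$ |

For $d\ge6$, take $s=11d/30$. By (3) and (4), $p(1)<0.39$ and $p(0)>1.59$. Thus $(\log f)'>1.2$ on $(0,s]$, and
$$\log\big(f(s)/f(d-2s)\big)>0.12d>\log2.$$

In all cases, therefore, $\rho<s$. We also have $3\rho\le d+1$. For $d\le5$ this follows from $\rho<3d/8$, and for $d\ge6$ from $\rho-\rho_3\le(\log 2)/1.2$.

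The maximum defining $R_{ij}(k)$ is attained at $z=0$. To see this, put $l=d-k$, $\psi=(\log f_l)'$, $a=\rho_i-k-z$ and $b=\rho_j+z/2$. Since $a\le l/2$ and $b\le l-a$, the logarithmic derivative in $z$ is
$$-\psi(a)-\psi(b)/2\le-\psi(a)/2\le0.$$

Write $a_j=p_{d,\rho_j}(1)$ and $A_j=p_{d,\rho_j}(0)$. Then $a_3\le a_1<A_1/4\le A_3/4$. By (1),
$$R_{12}(1)+2R_{32}(1)=\frac{2(a_1+a_3)}{A_1}<1,\qquad R_{13}(1)=\frac{4a_1}{A_3}<1.$$

Now suppose $2\le k+1\le\rho_i$, and put $l=d-k\ge3$. From $3\rho\le d+1$ we get $(\rho_i-k)/l\le1/3$ and $\rho_j\le l/2$. So $p_{l,\rho_i-k}(1)<1/3$ by (4), and $p_{l,\rho_j}(0)\ge1-1/l\ge2/3$ by (3). Hence
$$R_{ij}(k+1)=R_{ij}(k)\,\frac{2p_{l,\rho_i-k}(1)}{p_{l,\rho_j}(0)}\le R_{ij}(k).\qquad∎$$

### 4.2 Coupling and rigidity

Let $l\ge2$, and let $s_1,s_2,s_3>0$ have sum $l$. Let $P_j$ be the slice of $[0,1]^l$ with sum $s_j$. Let $\mathcal P$ be the polytope of $3\times l$ matrices $\xi$ with rows $\xi^j\in P_j$ and all column sums equal to 1. Interiors are always relative interiors.

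**Lemma 6.** *There is a probability measure $\pi$ on $\mathcal P$ under which each row $\xi^j$ is uniform on $P_j$.*

*Proof.* For two columns $a,b$, define a random move $K_{ab}$ as follows. Put $c_j=\xi^j_a+\xi^j_b$. Since $\sum c_j=2$, the lengths $\frac12\min(c_j,2-c_j)$ satisfy the triangle inequality. Choose vectors $z_j\in\mathbb R^3$ of these lengths with sum zero, and let $U$ be uniform on the unit sphere. Replace $(\xi^j_a,\xi^j_b)$ by
$$(c_j/2+z_j\cdot U,\ \ c_j/2-z_j\cdot U).$$
The result lies in $\mathcal P$, and its law depends continuously on $\xi$.

By Archimedes' theorem, $z_j\cdot U$ is uniform on $[-|z_j|,|z_j|]$. So row $j$ is resampled uniformly on its segment of $P_j$ in direction $\mathbf e_a-\mathbf e_b$. On densities in $L^2(P_j)$, this acts as an orthogonal projection $E_{ab}$.

Start from the uniform measure on $\mathcal P$, and repeatedly apply $K_{ab}$ with a uniformly random pair $a,b$. The average of the projections $E_{ab}$ fixes only constants, because the directions $\mathbf e_a-\mathbf e_b$ span the slice. By the mean ergodic theorem, any weak limit $\pi$ of the time averages has uniform rows. It is also stationary for the chain. ∎

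Call a pair of columns of an interior matrix *free* if all three sums $c_j$ are less than 1. The triangle is then nondegenerate. The new column $a$ has positive density on the interior of an ellipse centred at $(c_j/2)_j$, and this ellipse projects onto each interval $(0,c_j)$.

We also use the following standard fact, proved by taking mixed distributional derivatives.

$(*)$ If locally integrable functions satisfy $g_1(x)+g_2(y)+g_3(c-x-y)=0$ almost everywhere on a convex open set, then each $g_j$ is a.e. affine on the corresponding projection of that set.

**Lemma 7.** *Take $l=d$ and $s_j=\rho_j$. Let $g_j\in L^1(P_j)$ have mean $\bar g_j$, and suppose $G(\xi)=\sum_j g_j(\xi^j)\ge0$ a.e. on $\mathcal P$. Then $\sum\bar g_j\ge0$. If equality holds, each $g_j$ is a.e. affine and $G=0$ a.e.*

*Proof.* Averaging over small balls shows that $G\ge0$ at every interior matrix whose rows are Lebesgue points. So $G\ge0$ almost surely under any measure whose rows have absolutely continuous laws. Integrating against $\pi$ gives the inequality.

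Let $\mathcal C$ be the set of those $G$ for which equality holds. They vanish $\pi$-almost surely. By the previous paragraph, $\mathcal C$ is closed under $G\mapsto K_{ab}G=\sum_j E_{ab}g_j$. Call an interior matrix *good* if all $G\in\mathcal C$ vanish a.e. on some neighbourhood of it.

*The matrix $\xi_0$ with equal columns is good.* By stationarity, the support of $\pi$ is closed under averaging two columns. Minimising the sum of squared entries shows that it contains $\xi_0$. Near $\xi_0$ all pairs are free. So from any starting point near $\xi_0$, the moves $K_{12},K_{23},\dots,K_{d-1,d}$ produce a positive density on a fixed neighbourhood of $\xi_0$. By stationarity, $\pi$-null subsets of that neighbourhood are Lebesgue-null.

*If $\xi$ is good and the pair $a,b$ is free, then every interior matrix differing from $\xi$ only in these columns is good.* Indeed, $K_{ab}G$ vanishes a.e. near $\xi$. So for almost every nearby choice of the other columns, $G$ vanishes a.e. on the ellipse. By $(*)$, the $g_j$ are affine on their entire segments. Hence $G$ vanishes for almost all values of columns $a,b$.

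This finishes the case $d=2$. For $d\ge3$, put $\mu_j=\rho_j/d<3/8$. For $y\in P_j^\circ$, let $\xi(y)$ be the matrix whose row $j$ is $y$ and whose other rows are
$$\xi^i=\frac{\mu_i}{1-\mu_j}(\mathbf 1-y).$$
These other rows have all entries below $3/5$.

*If $\max_a y_a<3/5$, then $\xi(y)$ is good.* Induct on the number of entries of $y$ different from $\mu_j$. Choose $y_a<\mu_j<y_b$ and replace them by $\mu_j$ and $y_a+y_b-\mu_j$. This changes only columns $a,b$ of $\xi(y)$. The pair is free, since
$$y_a+y_b<\tfrac38+\tfrac35<1,\qquad\frac{\mu_i(2-y_a-y_b)}{1-\mu_j}<\mu_i+\frac{\mu_i}{1-\mu_j}<\tfrac38+\tfrac35.$$

By $(*)$, each $g_j$ is affine on the convex set $\{y\in P_j^\circ:\max_a y_a<3/5\}$. These three affine functions sum to zero near $\xi_0$, hence on all of $\mathcal P$. Subtract them. The inequality $G\ge0$ near $\xi(y)$ now gives $g_j\ge0$ a.e. near every $y\in P_j^\circ$. Since the means sum to zero, all $g_j$ vanish. ∎

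### 4.3 Discretisation

**Lemma 8.** *Fix $l\ge2$ and $c,\delta>0$. There is $K'$ such that the following holds for large $N$. Let $\mathbf b\in\{N,N+1\}^l$, and let $s_1\ge0$ and $s_2,s_3\ge cN$ be integers with sum $\sigma(\mathbf b)$. To each integer vector $x\in[0,(1-\delta)N]^l$ with $\sigma(x)=s_1$, we can assign random integer vectors $y^2,y^3$ with $x+y^2+y^3=\mathbf b$ and $\sigma(y^j)=s_j$, such that:*

* *all entries of $y^2,y^3$ are at least $N/K'$;*
* *each outcome has probability at most $K'N^{1-l}$;*
* *$\sum_x\Pr_x(y^j=y)\le f_l(s_1/N)/f_l(s_j/N)+\delta$ for every $y$ and $j=2,3$.*

*Proof.* Let $\tau>0$ be small. Suppose first that $s_1\ge\tau N$. Sample $\xi$ from Lemma 6 with row sums $s_j'=ls_j/\sigma(\mathbf b)$, and put
$$\zeta^j=N\big((1-\tau)\xi^j+\tau s'_j\mathbf 1/l\big).$$
For $j=1,2$ and $a<l$, set $y^j_a=\lfloor\zeta^j_a\rfloor+U^j_a$, where the $U^j_a$ are independent and uniform on $\{1,\dots,H\}$ and $H=\lfloor\tau^3N\rfloor$. The row sums $s_j$ and column sums $\mathbf b$ determine the remaining entries. All entries are $\Omega(\tau^2N)$, and each matrix has probability at most $H^{-2(l-1)}$.

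The density of $\zeta^j$ is at most $((1-\tau)N)^{1-l}/f_l(s_j')$. A given value of $y^j$ requires $\zeta^j$ to lie in a box of side $H+O(1)$, and then has conditional probability at most $H^{1-l}$. (For $j=3$, first condition on $U^2$.) Hence
$$\Pr(y^j=y)\le\frac{1+C_l\tau}{f_l(s_j/N)N^{l-1}}.$$
Multiply this law by $f_l(s_1/N)N^{l-1}/(1+C_l\tau)$. Each value $x$ of $y^1$ now has weight at most 1, and the shortfalls from 1 total $O(\tau N^{l-1})$. Each value of $y^j$ has weight at most $f_l(s_1/N)/f_l(s_j/N)$.

If $s_1<\tau N$, start with zero weights instead. The total shortfall is again $O(\tau N^{l-1})$.

For each $x$ in the statement, spread its shortfall uniformly over the integer vectors $y^2$ of sum $s_2$ within distance $c'\delta N$ of $\frac{s_2}{s_2+s_3}(\mathbf b-x)$, where $c'$ is small. There are $\Omega((\delta N)^{l-1})$ of them, and the resulting $y^2,y^3$ have entries $\Omega(\delta N)$. This adds $O(\tau\delta^{1-l})$ to the weight of any value of $y^j$, which is at most $\delta$ for small $\tau$. ∎

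## 5. Pairing in fibres

In this section we work along a sequence $n\to\infty$, with sets $C\subseteq[n]^d$, integers $r=(\rho+o(1))N$ and tilts $\lambda$. Put $t=\|\lambda\|$. When $d=2$, we assume that
$$C\subseteq\{0.79n\le\sigma\le1.61n\}.\tag{5}$$

A *fibre* is a set $\{v\}\times\{0,\dots,N\}\subseteq Q$ together with a type $j$. We denote it by $v$, and write $h(v)=h_j(v)$, $\lambda(v)=\lambda_j(v)$ and $\hat v=(v,h(v))\in\mathbb Z^d$. It is *central* if $0\le h(v)\le N+1$. Let $\chi$ be the indicator of the central fibres. Sums over fibres range over types 1 and 3.

### 5.1 Separating summands from sums

We define windows $W_j\subseteq Q$, and put $C_j=\iota_j^{-1}(C)\cup(Q\setminus W_j)$.

For $d\ge3$, call a fibre *usable* if $h(v)\ge(N-r)/2$. This bound is $-\Omega(N)$, since $\rho>1$. Let $W_j$ be the union of the usable fibres of type $j$. The sets $\iota_1W_1$ and $\iota_3W_3$ are disjoint, because a common point would give usable fibres with
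$$h_1(v)+h_3(v')=N+1-r-m<N-r.$$

For $d=2$, call every fibre usable, and let $W_j=\{\sigma\le(\rho_j+0.1)N\}$. Again $\iota_1W_1$ and $\iota_3W_3$ are disjoint. By (5), all points of $C_j$ have $\sigma\ge(\rho_j-0.02)N$. So every solution of $x^1+x^2+x^3=N\mathbf 1$ with $x^j\in C_j$ lies inside the windows.

A *fibre triple* $T$ consists of usable fibres $v,v',v''$, one of each type, with $v+v'+v''=N\mathbf 1$. Let $e(T)$ count the solutions of $x^1+x^2+x^3=N\mathbf 1$, $x^j\in C_j$, lying in these fibres. Put $e(v)=\sum_{T\ni v}e(T)$. In both cases $\sum_Te(T)\le e(C)$.

Let $D(v)$ be the number of points of $v$ missing from $C_j$, and put $\alpha(v)=\min(h(v)^+,N+1)$. Then $\sum\alpha=n^d-|S_{r+d}|$. Disjointness of the windows gives
$$\sum(D-\alpha)\le M-|C|,\qquad\sum|D-\alpha|\le|C\triangle S_{r+d}|.\tag{6}$$

Define
$$\beta=\alpha+\chi\lambda,\qquad\phi=D-\beta,\qquad\Phi=\sum|\phi|.$$
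To count misplaced points, let $\omega(v)$ be the length of the part of
$$[N+1,\infty)\cup\bigcup_{(v,x)\in C_j}[x,x+1)$$
that lies below $\beta(v)$. Then $\phi^-\le\omega$, and $\omega(v)=0$ if $h(v)<0$.

### 5.2 The pairing inequalities

Let $T=\{v,v',v''\}$ be a fibre triple, and put $B=N+1-D(v')-D(v'')$. A present point at height $x$ in $v$ pairs height $y$ in $v'$ with height $N-x-y$ in $v''$. There are $N+1-x$ such pairs, and each missing point spoils at most one. So if $x<B$, the point lies in a solution.

Hence $v$ has at most $e(T)$ present points below $B$. This gives
$$D(v)+D(v')+D(v'')\ge N+1-e(T),\tag{7}$$
$$\omega(v)\le e(T)+\phi^+(v')+\phi^+(v'')+|\beta(v)+\beta(v')+\beta(v'')-N-1|.\tag{8}$$
If all three fibres are central, then (2) and (7) give
$$\phi(v)+\phi(v')+\phi(v'')\ge-e(T).\tag{9}$$

### 5.3 Choosing partners

Fix a small $\delta>0$. For a fibre $v$ of type $i$ with $h(v)\ge0$, put
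$$J=J(v)=\{a\le d:\hat v_a>(1-\delta)N\},\qquad k=|J|.$$
For small $\delta$ we have $k\le\rho_i$, so $d-k\ge2$. We choose random *partners* $v',v''$ of the other two types with
$$\hat v+\hat v'+\hat v''=(N,\dots,N,N+1).$$
In each coordinate of $J$, split the remainder as evenly as possible, breaking ties by independent fair coins. Then apply Lemma 8 to the other $d-k$ coordinates, with the row sums required by the types.

This has the following properties, with $K'=K'(\delta)$.

**(P1)** Each outcome has probability at most $K'/N$, and at most $K'N^{-m}$ if $J=\emptyset$.

**(P2)** The coordinates of $\hat v'$ and $\hat v''$ are at most $\delta N$ on $J$, and at least $N/K'$ off $J$.

**(P3)** The partners are usable. The last term of (8) is zero unless $h(v)=N+2$, when it is at most $t$.

Indeed, if $h(v)\le N+1$, all three fibres are central. Otherwise $\beta(v)=N+1$, and both partners have $(N-r)/2\le h\le0$. The value $h=0$ occurs only when $h(v)=N+2$.

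The *load* on a fibre is the expected number of times it is chosen as a partner, with types 1 and 2 identified.

**(P4)** All loads are $O(1)$, uniformly in $\delta$. The load from fibres with a given nonempty set $J$ is at most $\theta+O(\delta)$.

To see this, fix a partner of type $j$ and a nonempty $J$. In each coordinate of $J$, the probabilities of producing its entry, summed over the possible entries of $\hat v$, total at most $\frac12+1+\frac12=2$. The relevant row sums in Lemma 8 are
$$(\rho_i-k-z+O(\delta))N\quad\text{and}\quad(\rho_j+z/2+O(\delta))N,\qquad z=(h(v)/N-1)^+.$$
So type $i$ contributes at most $R_{ij}(k)+O(\delta)$. In total, type 1 receives at most $R_{12}+2R_{32}+O(\delta)$, and type 3 at most $R_{13}+O(\delta)$. Now apply Lemma 5. For $J=\emptyset$, Lemma 8 gives $O(1)$ directly.

Averaging (8) over the partners and summing over $v$, with $\delta$ fixed, gives
$$\sum\omega=O\big(\Phi+e(C)/N+tN^{m-1}\big).\tag{10}$$

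### 5.4 Only tilts are nearly cost-free

**Lemma 9.** *Suppose that $\Phi>0$, that $e(C)/N+tN^{m-1}=o(\Phi)$, and that $\sum\phi\le o(\Phi)$. Then, along a subsequence, there are tilts $\lambda'$ with*
$$\|\lambda'\|=O(\Phi/N^m),\qquad\sum|\phi-\chi\lambda'|=o(\Phi).$$

*Proof.* For each fibre $v$ of type $j$, place mass $\phi^\pm(v)/\Phi$ at $\hat v/N$. These measures have uniformly bounded mass and support. Pass to weak limits $\nu_j^\pm$, which live on the hyperplane $\sigma=\rho_j$. Write $\nu^\pm=\nu_1^\pm+\nu_3^\pm$. By hypothesis, $\nu^+-\nu^-$ has total mass at most zero.

Let $P_j$ be as in Lemma 7, and let $X$ be the complement of $P_1^\circ\cup P_3^\circ$.

*The boundary.* If $J(v)=\emptyset$, then (8) and (P1) give
$$\phi^-(v)\le K'N^{-m}(2\Phi+e(v)).$$
The terms involving $e(v)$ have total $o(\Phi)$. So on $\{\max_a x_a<1\}$, the measure $\nu_j^-$ is absolutely continuous with respect to volume on $P_j$. In particular,
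$$\nu^-(X)=\nu^-\{\max_a x_a\ge1\}.$$

Next, average (8) and sum over the fibres with $J(v)\ne\emptyset$. By (P2), a partner determines $J$ unless it has a coordinate in $[N/K',\delta N]$. Using (P1), (P3) and (P4), and letting $n\to\infty$, we get
$$\nu^-(X)\le(\theta+O(\delta))\,\nu^+\{\min_a x_a\le\delta\}+O(1)\,\nu^+\{0<x_a\le\delta\text{ for some }a\}.$$
Letting $\delta\to0$ yields
$$\nu^-(X)\le\theta\,\nu^+(X).\tag{11}$$

*The interior.* Let $\nu_j$ be the restriction of $\nu_j^+-\nu_j^-$ to $P_j^\circ$. Its singular part is nonnegative, by the above. Let $g_j$ be the density of its absolutely continuous part.

Take a smooth $\psi\ge0$ with compact support in the interior of $\mathcal P$, viewed as a function of the first two rows. Multiply (9) by $\psi(v^1/N,v^2/N)/(N^m\Phi)$ and sum over fibre triples. In the limit,
$$\sum_{j=1}^3\int\psi_j\,d\nu_j\ge0,$$
where $\psi_j$ is the marginal of $\psi$ on row $j$. Thus the sum of the three measures $\nu_j\otimes\text{Lebesgue}$ is nonnegative on the interior of $\mathcal P$. Taking absolutely continuous parts gives $\sum_jg_j(\xi^j)\ge0$ a.e. By Lemma 7 and (1),
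$$\int g_1+\int g_3=f(\rho_3)(2\bar g_1+\bar g_3)\ge0.\tag{12}$$

The total mass is at most zero and $\theta<1$. So (11) and (12) force $\nu^\pm(X)=0$, zero singular parts, and equality in (12). By Lemma 7, the $g_j$ are affine and sum to zero on $\mathcal P$. Therefore $\lambda'_j(v)=\Phi N^{-m}g_j(v/N)$ defines a tilt.

*Strong convergence.* Put $\phi'=\phi-\chi\lambda'$. It satisfies (9), and the signed measures given by $\phi'/\Phi$ tend weakly to zero.

Let $v/N$ range over a compact subset of $P_j^\circ$. Average (9) for $\phi'$ over the other two fibres, using a fixed narrow smooth bump centred at the matrix $\xi(v/N)$ from Lemma 7. (Its definition also makes sense for $d=2$.) These test functions are equicontinuous, so uniformly in $v$,
$$\phi'(v)\ge-o(\Phi N^{-m})-O(e(v)N^{-m}).$$
Thus $(\phi')^-$ has total $o(\Phi)$ on the compact set.

Since $\nu^\pm(X)=0$, the total of $|\phi'|/\Phi$ outside a suitable compact set is eventually as small as we like. Hence $\sum(\phi')^-=o(\Phi)$. Together with $\sum\phi'=o(\Phi)$, this proves the lemma. ∎

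## 6. Proof of Theorem 3

Suppose the theorem fails. Then there is a sequence of sets $C$, with $n\to\infty$, such that $\Delta(C)>0$ and $\kappa=\kappa(C)=o(\Delta(C))$. In particular $\kappa=o(n^d)$. We pass to subsequences freely and derive the contradiction $\Delta(C)=O(\kappa)$.

**Step 0: arranging (5) when $d=2$.** Apply the removal lemma in $(\mathbb Z/2n\mathbb Z)^2$, and then the source theorem. They show that $C$ differs from the stripe $\{\frac45n\le\sigma<\frac85n\}$ in $o(n^2)$ points.

A point $p$ violating (5) forms $\Omega(n^2)$ Schur triples with two points of the stripe. If $\sigma(p)<0.79n$, use $y$ and $p+y$ with $y$ near $\frac23(n\mathbf 1-p)$. If $\sigma(p)>1.61n$, use $y$ and $p-y$ with $y$ near $p/2$.

All but $o(n^2)$ of these pairs lie in $C$. So $C$ has $O(e(C)/n^2)=O(\kappa)$ such points. Deleting them changes $\Delta$ and $\kappa$ by $O(\kappa)$, so we may assume (5).

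**Step 1: choosing the best tilt.** Take $r=\lfloor\rho N\rfloor$, and choose $\lambda$ to minimise $\Phi$ among all tilts. The central fibres of each type contain a box of side $\Omega(N)$, so $\sum\chi|\lambda|=\Omega(tN^m)$. Comparison with the zero tilt gives $t=O(N)$.

The centroid of $P_j$ is $\rho_j\mathbf 1/d$. By (1) and (2),
$$\sum\chi\lambda=N^m\sum_{j=1,3}f(\rho_j)\,\lambda_j(N\rho_j\mathbf 1/d)+O(tN^{m-1})=O(tN^{m-1}).$$
So (6) gives $\sum\phi\le\kappa+O(tN^{m-1})$. If $\kappa+tN^{m-1}=o(\Phi)$, then Lemma 9 produces a better tilt $\lambda+\lambda'$. Hence
$$\Phi=O(\kappa+tN^{m-1}).\tag{13}$$

**Step 2: the tilt is small.** We claim that
$$t^2N^{m-1}=O(\Phi+\kappa+N^{m-1}).\tag{14}$$
We may assume that $t$ exceeds a large constant.

Let $B_j\subset(0,1)^m$ be a small closed neighbourhood of $\rho_j\mathbf 1/m$ within the hyperplane $\sigma=\rho_j$. A tilt with $\lambda_j=0$ on $NB_j$ for all $j$ has the form $\lambda_j(v)=\gamma(\rho_jN-\sigma(v))$, and then (2) forces $\gamma=0$. By equivalence of norms, some $|\lambda_j|$ is therefore $\Omega(t)$ at a point of $NB_j$. So $|\lambda_j|\ge ct$, with constant sign, on a ball of radius $c'N$ about that point. Let $c''>0$ be sufficiently small.

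If the sign is negative, consider the $\Omega(tN^{m-1})$ fibres in the ball with $0\le h\le c''t$. Each has $\phi=D-h-\lambda\ge ct/2$, which proves (14).

If the sign is positive, consider the $\Omega(tN^{m-1})$ fibres $v$ in the ball with $-c''t\le h<0$. They are usable. Each lies in $\Omega(N^m)$ fibre triples whose other two fibres are central, obtained by splitting $(N,\dots,N,N+1)-\hat v$ roughly in proportion to the other two $\rho_i$. Averaging (7) over these and using (2) gives
$$\phi(v)=D(v)\ge h(v)+\lambda(v)-O\big(N^{-m}(\Phi+e(v))\big).$$
Here $h(v)+\lambda(v)\ge ct/2$, so summing over $v$ proves (14).

Combining (10), (13) and (14),
$$\Phi+t^2N^{m-1}+\sum\omega=O(\kappa+N^{m-1}).\tag{15}$$
In particular $t=o(N)$, so $I=I(r,\lambda)$ is a template.

**Step 3: the case $\kappa=\Omega(N^m)$.** We count $C\setminus I$ fibre by fibre:

* a central fibre contributes at most $\omega(v)+1$, where the 1 comes from rounding;
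* a fibre with $h>N+1$ contributes at most $\omega(v)$;
* a fibre with $h<0$ contributes at most $t$, and nothing unless $h>-t$.

By (15), $|C\setminus I|=O(\kappa+N^m)$. So $\Delta(C)=O(\kappa)$, a contradiction.

**Step 4: the case $\kappa=o(N^m)$.** By (15), $\Phi=o(N^m)$ and $t=o(\sqrt N)$.

Since $D-\alpha$ is integer-valued, the average of $\exp(2\pi\mathrm i\lambda_1(v))$ over a central box of side $\Omega(N)$ tends to 1. This average factors into geometric sums with frequencies $w_a=O(t/N)=o(1)$. Hence $Nw_a\to0$ for each $a$. So for some integer $b$, uniformly on $V$,
$$\lambda_1=b+o(1),\qquad\lambda_3=-2b+o(1).$$

Let $I'=I(r+b,0)$, a straight template. Its thresholds are integers equal to $h+\lambda+o(1)$. The count in Step 3 applies to $I'$ with the rounding error 1 replaced by $o(1)$, and gives $|C\setminus I'|=o(N^m)$. Since $|I'|\le M$,
$$|C\triangle I'|\le2|C\setminus I'|+\kappa=o(N^m).$$

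Now apply Section 5 afresh, with $r+b$ in place of $r$ and with the zero tilt. By (6), the new function $\phi$ satisfies $\sum\phi\le\kappa$ and $\Phi=o(N^m)$. It is integer-valued, so its support has size $o(N^m)$.

Suppose that $\Phi>0$ and $\kappa=o(\Phi)$. Lemma 9 gives a tilt with $\|\lambda'\|=O(\Phi/N^m)$ and $\sum|\phi-\chi\lambda'|=o(\Phi)$. But the support of $\phi$ alone contributes $\Phi-o(\Phi)$ to this sum, which is impossible.

Hence $\Phi=O(\kappa)$, and (10) gives
$$\Delta(C)\le|C\setminus I'|\le\sum\omega=O(\kappa).$$
This final contradiction proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
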